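# Negotiating with Many Buyers without Commitment

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper studies a seller who negotiates with several privately informed buyers and cannot commit to future offers. In each period she may name a price to one buyer, and she may return to buyers who have turned her down. With one buyer and frequent offers, the outcome is classical. If the lowest value exceeds her cost (the *gap* case), the Coase conjecture holds. Otherwise, she can earn anything up to the monopoly revenue. We give the analogous results for many buyers with independent, possibly asymmetric, continuous value distributions that share a lowest value.

Without a gap, the limiting equilibrium revenues are exactly those between zero and the revenue of Myerson's optimal auction. This holds for any number of buyers and any matroid supply constraint. A seller who runs a sequence of auctions is known not to reach this benchmark. With a gap, one item, and at least two buyers, the Coase conjecture fails. In some equilibria competition is worthless. In others the seller earns as much as the best auction that always sells, and real delay can earn her more. Myerson's revenue is then attainable if and only if his auction always sells. Both results rest on an explicit pure-strategy punishment, which holds the seller's revenue within $O(1-\delta)$ of the lowest value at every belief.

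## 1 Introduction

Houses, firms, and supply contracts often change hands through negotiation. The seller names a price to one party, is refused, tries another, and perhaps comes back to the first. Nothing binds her to a reserve price or to an order of approach, and the buyers know this.

For a single buyer, the consequences are well understood. If his lowest possible value exceeds the seller's cost, equilibrium is essentially unique, and the price falls to that value as offers become frequent (Fudenberg, Levine and Tirole, 1985; Gul, Sonnenschein and Wilson, 1986). This is the conjecture of Coase (1972). If there is no such gap, reputational equilibria support any revenue between zero and the monopoly revenue (Ausubel and Deneckere, 1989).

For several buyers, the theory has concentrated on sellers who run an auction in each period. With a gap, revenue tends to that of an auction with no reserve (McAfee and Vincent, 1997). Without a gap the same is true once there are three bidders, so the Ausubel–Deneckere theorem does not carry over (Liu, Mierendorff, Shi and Zhong, 2019).

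We return to the original protocol of take-it-or-leave-it offers and add buyers to it. To our knowledge, the equilibrium revenues of this game had not been determined even for two buyers with uniform values. Two questions arise. Does competition guarantee the seller anything? And can she recover the revenue of the optimal auction?

### 1.1 Model and Contributions

There are $n$ buyers with independent private values. Their distributions may differ and need not be regular. They share a lowest value $\ell\ge0$ and satisfy a mild condition near it. The seller has zero cost and makes at most one public offer per period. We study perfect Bayesian equilibria as the common discount factor $\delta$ tends to $1$. Write $\mathrm{OPT}$ for the revenue of the optimal auction of Myerson (1981).

**Results: No Gap.** When $\ell=0$, the limiting equilibrium revenues form exactly the interval $[0,\mathrm{OPT}]$ (Theorem 2). This holds for one item, for $k$ identical items, and for any matroid constraint. For example, with one item and three buyers uniform on $[0,1]$, symmetric equilibria of sequential auctions yield $1/2$ in the limit, while negotiation can yield $\mathrm{OPT}=17/32$. The ability to run an auction gives the seller a fallback too attractive for her to be disciplined.

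**Results: Gap.** When $\ell>0$, we consider one item and $n\ge2$. Let $\mathrm{ALL}$ be the best revenue of an auction that always sells. Every revenue in $[\ell,\mathrm{ALL}]$ arises in the limit (Theorem 3). The interval extends above $\mathrm{ALL}$ by an explicit amount, which is positive for identical regular buyers whenever the optimal reserve binds. A second buyer thus overturns both the uniqueness and the immediate trade of the one-buyer model. We also show that $\mathrm{OPT}$ is attainable if and only if $\mathrm{OPT}=\mathrm{ALL}$. When these differ, we bound the highest equilibrium revenue on both sides but do not compute it.

Ausubel and Deneckere punish the seller with a stationary Coasian equilibrium. With many buyers the belief is multidimensional, and one would expect competition to prop up her revenue. We therefore construct punishments directly (Theorem 1). When a buyer rejects an unexpected offer, the seller goes on to offer that same buyer a very low price. The rare event that he rejects again leads to a profitable continuation, and its probability is tuned to make her just willing to comply.

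### 1.2 Related Work

The closest work on negotiation is by Fudenberg, Levine and Tirole (1987) and De Fraja and Muthoo (2000). In the former, a seller may abandon her buyer for a new one, and the link between his willingness to accept and her eagerness to leave creates multiple equilibria. The latter allows recall, with two buyers, two possible values, and a switching cost. It finds that a pessimistic seller may never approach the second buyer. Our warmup is a continuous version of this observation, and its logic goes back to Diamond (1971). Under complete information, Abreu and Manea (2025) obtain a wide range of outcomes when a failed negotiation may favor the buyer involved. Our punishments have this feature too.

The auction results above are for symmetric bidders. Skreta (2015) treats general mechanisms over a finite horizon. Bulow and Klemperer (1996) compare auctions with negotiations in which the seller has full commitment power.

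We borrow several ideas. Answering every deviation with a fresh worst continuation is due to Abreu (1988). Using delay in place of a reserve price is due to Ausubel and Deneckere (1989). Describing equilibrium paths by a floor on the seller's continuation revenue follows Liu et al. (2019). The new ingredient is the construction showing that under negotiation this floor is essentially $\ell$, whatever the number of buyers.

## 2 Notation and Preliminaries

**Game Description.** The sets of buyers who can be served together are the independent sets of a matroid on $\{1,\dots,n\}$, in which every singleton is independent. A buyer is *active* if he has not been served and can feasibly be added to those who have. In each period $t=0,1,\dots$, the seller either passes or offers a price $p\ge0$ to an active buyer, who accepts or rejects. All actions are public. A sale in period $t$ gives the seller $\delta^tp$, and gives a buyer with value $v$ the payoff $\delta^t(v-p)$. Write $\Delta=1-\delta$.

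**Values.** Buyer $i$ has an independent private type $r_i\sim U[0,1]$ and value $v_i(r_i)$. We maintain the following throughout.

**Assumption 1.** *Each $v_i$ is continuous and strictly increasing. There are $\ell\ge0$ and $\kappa\ge\max(1,\ell)$ such that $d_i(r):=v_i(r)-\ell$ satisfies $r/\kappa\le d_i(r)\le\kappa r$ for all $i$ and $r$.*

This holds for atomless distributions with supports $[\ell,h_i]$ and densities bounded above and away from zero near $\ell$. All values are at most $H=\ell+\kappa$. We treat two regimes:

- *No gap:* $\ell=0$, with any $n\ge1$ and any matroid.
- *Gap:* $\ell>0$, with $n\ge2$ and one item.

**Equilibrium.** In a perfect Bayesian equilibrium (PBE), the seller and every buyer type act optimally after every history. Beliefs are common and independent across buyers. A response changes only the belief about the responder, by Bayes' rule if it had positive probability. The seller's actions do not change beliefs. A number $R$ is *attainable* if its distance from the set of PBE revenues tends to $0$ as $\delta\to1$. The set of attainable numbers is closed.

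**Benchmarks.** Let $\bar R_i$ be the least concave majorant of $(1-r)v_i(r)$. The ironed virtual value $\varphi_i$ is minus its right derivative. It is nondecreasing, and Assumption 1 places it in $[\ell-\kappa,H]$. For nondecreasing $x:[0,1]\to[0,1]$, put
$$\mathrm{Rev}_i(x)=\int_0^1\Big(v_i(r)x(r)-\int_0^r x\,dv_i\Big)dr .$$
We use two facts from Myerson (1981).

1. In a Bayesian incentive compatible, interim individually rational mechanism with interim allocation $x_i$, buyer $i$'s expected payment is at most $\mathrm{Rev}_i(x_i)$.
2. We have $\mathrm{Rev}_i(x)\le\int_0^1\varphi_ix\,dr$, with equality if $x(r)$ depends only on $\varphi_i(r)$.

The optimal revenue is
$$\mathrm{OPT}=\mathbb E\Big[\max_{S\text{ feasible}}\sum_{i\in S}\varphi_i(r_i)\Big],$$
and for one item, $\mathrm{ALL}=\mathbb E[\max_i\varphi_i(r_i)]$. A PBE induces a mechanism whose allocations are the discounted probabilities of sale. Hence no PBE earns more than $\mathrm{OPT}$.

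## 3 Warmup: Two Buyers with Linear Demand

Take one item and two buyers with $v_i(r)=\ell+r$. First let $\ell=1$. A second-price auction is optimal and earns $4/3$.

**A Low-Revenue Equilibrium.** Suppose the seller always offers $\ell$ to the buyer she last approached, starting with buyer 1. Consider a deviation to a price $\ell+\Delta y$, offered to a buyer believed to have a type uniform on $[0,q]$. He expects the price $\ell$ next period, so he accepts exactly when $r\ge y$. For $0\le y\le q$, the seller earns
$$\Big(1-\frac yq\Big)(\ell+\Delta y)+\frac yq\,\delta\ell=\ell+\Delta y\Big(1-\frac{y+\ell}{q}\Big).\tag{1}$$
Since $q\le1=\ell$, this is at most $\ell$. Higher prices are rejected, and lower ones are accepted and earn less. So these strategies form an equilibrium, and the second buyer is of no use to the seller.

**Using It as a Threat.** Any path on which the seller's continuation revenue never falls below $\ell$ can now be enforced. For instance, she can offer $3/2$ to buyer 1 and, if he refuses, sell to buyer 2 at price $1$. This earns nearly $5/4$. Alternating between the buyers in finer steps approaches $4/3$.

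**The Obstacle.** If $\ell<q$, then (1) exceeds $\ell$ for small $y$, and the threat is not credible. The gain from deviating is only of order $\Delta$, which suggests raising the punishment by that order. But a punishment with higher revenue has higher prices, and these make the next deviation more profitable. The general analysis finds a level at which this process stops.

## 4 General Analysis

Section 4.1 describes paths of play by the cutoff types they induce. Section 4.2 constructs the punishments, and Section 4.3 assembles them into equilibria. We use the constants
$$\sigma=\frac{\ell}{2\kappa},\qquad c=\frac{2^{-n}}{16\kappa},\qquad K=2\kappa(n+1),\qquad \bar\theta=\begin{cases}1/2&\ell=0,\\ \sigma&\ell>0.\end{cases}$$
Note that $\bar\theta\le1/2$. We assume throughout this section that $\Delta\le c\bar\theta^2/K^2$.

### 4.1 Basic Structural Results

A *state* $\omega=(S,q)$ consists of the served set $S$ and a cutoff $q_j\in(0,1]$ for each active buyer $j$. It represents the belief $r_j\sim U[0,q_j]$. It is *terminal* if no buyer is active. Otherwise, let $s(\omega)$ be the largest cutoff. When buyer $i$ is under discussion, $\omega+i$ is the state after he is served, and $\omega[y]$ is $\omega$ with $q_i$ replaced by $y$.

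**Definition 1.** *A* plan *is a possibly infinite tree whose nodes are labelled by states. A nonterminal node with state $\omega$ prescribes one of the following:*

- *a pass, leading to one child with state $\omega$;*
- *an offer to an active buyer $i$ with a* cutoff *$y\in[0,q_i)$, leading to an acceptance child with state $\omega+i$ and, unless $y=0$, a rejection child with state $\omega[y]$.*

Buyers *follow* a plan by accepting exactly when their type is at least the cutoff. At a given node, let $x_i(r)$ be the expected discounted probability that buyer $i$ of type $r\in[0,1]$ is served, when all follow the plan and the other types are drawn from the current belief. Higher types accept no later, so $x_i$ is nondecreasing. Put $u_i(r)=\int_0^rx_i\,dv_i$, and note that $0\le u_i\le d_i$.

Prices are determined by the cutoffs. An offer with cutoff $y>0$ carries the price
$$p=v_i(y)-\delta u_i^{\rm rej}(y),\tag{2}$$
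where the superscript refers to the rejection child. An offer with cutoff $0$ carries the price $\ell$. All these prices lie in $[\ell,v_i(y)]$.

**Lemma 1.** *If all buyers follow a plan, buyer $i$ of type $r$ receives $u_i(r)$ at each node. At an offer with cutoff $y>0$, he weakly prefers accepting if $r\ge y$ and rejecting if $r<y$.*

*Proof.* At an offer to $i$ with cutoff $y$, we have $u_i(r)=\delta u_i^{\rm rej}(r)$ for $r<y$ and $u_i(r)=v_i(r)-p$ for $r\ge y$. At other nodes, $u_i$ is $\delta$ times its average over the children. The buyer's payoff obeys the same recursion, which has only one bounded solution. Finally,
$$v_i(r)-p-\delta u_i^{\rm rej}(r)=\int_y^r(1-\delta x_i^{\rm rej})\,dv_i$$
has the sign of $r-y$. ∎

In particular, a plan from the initial state earns $\sum_i\mathrm{Rev}_i(x_i)$. The *revenue at a node* is the seller's expected discounted revenue from that node on, under its belief.

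**Definition 2.** *The* floor *is $B(\omega)=0$ at terminal states, and otherwise*
$$B(\omega)=\ell+\Delta\sum_{j\text{ active}}(2\kappa q_j-\ell)^+ .$$
*A plan is* admissible *if the revenue at every node is at least the floor. It is* tight *if it is admissible and equality holds at the root.*

At nonterminal states, $\ell\le B(\omega)\le\ell+2\kappa n\Delta\,s(\omega)$, and $B(\omega)=\ell$ when $s(\omega)\le\sigma$.

### 4.2 Punishments

We first need plans that clear the floor comfortably. A *pause of depth $\beta\in(0,1]$* consists of $T$ passes, where $T\ge0$ is least with $\delta^T\le\beta$. Thus $\delta\beta<\delta^T\le\beta$. The *reference plan* $G_i(\omega)$ is defined as follows.

- *No gap.* The seller repeats a cycle forever. It consists of a pause of depth $1/2$ and then one period for each buyer $j=1,\dots,n$. In that period, $j$ is offered half his current cutoff if he is active, and otherwise she passes. The index $i$ plays no role.
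- *Gap.* The buyers take turns in cyclic order, beginning with the one after $i$. While $s>\sigma$, the buyer whose turn it is is offered half his current cutoff. Once $s\le\sigma$, he is offered the cutoff $0$.

In both regimes a buyer who rejects loses at least half of the discounted surplus, through delay in the first and through competition in the second. This keeps prices up.

**Lemma 2.** *Reference plans are admissible. At a nonterminal node, the revenue is at least $\ell+cs$ if $s>\sigma$, and equals $\ell$ otherwise.*

The proof is in Appendix A. The next lemma is the core of the argument. It answers any offer with a tight plan in which the buyer expects a low price.

**Lemma 3.** *Let $i$ be active in $\omega$ and let $p>\ell$. There are $y\in(0,q_i]$ and a tight plan from $\omega[y]$ such that $P=v_i(y)-\delta u_i(y)$, computed at the root of this plan, satisfies:*

1. *$P\le p$, with equality if $y<q_i$;*
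2. *$P+\delta B(\omega+i)\le B(\omega[y])+2\kappa\Delta y$.*

*In particular, taking $p>H$ shows that every state has a tight plan.*

The plan begins with a second offer to buyer $i$, with cutoff $\theta y$. If he rejects that too, the reference plan follows. We choose $y$ and $\theta$ together so that type $y$ is indifferent and the seller's revenue equals the floor.

The second property holds for the following reason. If the reference plan is worth more than the floor, tightness forces the proceeds from an acceptance below the floor. If it is worth less, then $\theta=O(\Delta)$, and the proceeds exceed the floor only by $O(\Delta^2y)$. The full proof is in Appendix B.

### 4.3 Enforcement

**Theorem 1.** *In either regime, every admissible plan from the initial state is the path of a pure-strategy PBE. In particular, some PBE has revenue at most $\ell+2\kappa n(1-\delta)$.*

*Proof.* We assign to each history a node of an admissible plan, whose state gives the beliefs about active buyers. Play begins at the root of the given plan and follows the current plan as long as the seller complies. Suppose she deviates in state $\omega$.

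- After a pass, play moves to a tight plan from $\omega$.
- An offer $p\le\ell$ to buyer $i$ is accepted by every type, and play moves to a tight plan from $\omega+i$. If it is nonetheless rejected, beliefs are unchanged and play moves to a tight plan from $\omega$. The rejection of a prescribed offer with cutoff $0$ is handled in the same way.
- After an offer $p>\ell$ to buyer $i$, acceptance leads to a tight plan from $\omega+i$. Rejection leads to the plan of Lemma 3. With $u_i$ taken from that plan, type $r$ accepts if and only if $v_i(r)-\delta u_i(r)\ge p$.

In the last case, $v_i-\delta u_i$ is strictly increasing. So by property 1, the types in $[0,q_i]$ who reject are those below $y$, up to a single point. Beliefs therefore obey Bayes' rule.

Continuation payoffs are bounded and discounted, so it suffices to check one-period deviations. Buyers respond optimally to prescribed offers with positive cutoffs by Lemma 1, and to other offers above $\ell$ by construction. Accepting a price of at most $\ell$ is optimal because $u_i\le d_i$.

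For the seller, compliance yields at least $B(\omega)$, and we show that no deviation yields more. A pass, or an offer with $y=q_i$, yields $\delta B(\omega)$. An offer $p\le\ell$ yields at most $\ell+\delta B(\omega+i)$. This is at most $B(\omega)$, since with a gap $\omega+i$ is terminal, and without one it has fewer active buyers than $\omega$.

In the remaining case, $y<q_i$ and $p=P$. Write $\rho=y/q_i$ and $B'=B(\omega[y])\ge\ell$. By property 2, the deviation yields
$$\begin{aligned}
(1-\rho)\big(p+\delta B(\omega+i)\big)+\rho\delta B'
&\le B'+(1-\rho)\,2\kappa\Delta y-\rho\Delta\ell\\
&=B'+\rho\Delta\big(2\kappa(q_i-y)-\ell\big)\\
&\le B'+\Delta\big[(2\kappa q_i-\ell)^+-(2\kappa y-\ell)^+\big]\\
&=B(\omega).
\end{aligned}$$
The last inequality holds because the bracket is nonnegative and at least $2\kappa(q_i-y)-\ell$. This proves the first claim. The second follows by applying it to a tight plan. ∎

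Without a gap, the order of this bound is optimal. A price just below $\Delta v_i(1/2)$ is accepted by all types above $1/2$ in any PBE, so the worst equilibrium revenue is $\Theta(1-\delta)$.

The low revenue is not the result of delay. The following is proved at the end of Appendix B.

**Corollary 1.** *With one item and $n\ge2$, fix any buyer $i$. In some PBE with revenue $\ell+O(1-\delta)$, buyer $i$ buys in the first period with probability $1-O(1-\delta)$.*

## 5 Revenue Guarantees

By Theorem 1, it remains to find admissible plans with high revenue. The seller works down through the buyers' ironed virtual values in small steps, and pauses when she reaches zero. Without a gap the floor is nearly zero, so the pause can be nearly permanent. With a gap, it must leave her at least $\ell$.

To quantify this, consider the auction that always sells the item to the highest ironed virtual value, breaks ties by index, and charges the winner his threshold value. Its revenue is $\mathrm{ALL}$. We have $\mathrm{ALL}<\mathrm{OPT}$ exactly when the event $E=\{\varphi_i(r_i)<0\text{ for all }i\}$ has positive probability. In that case, let $W_0\ge\ell$ be the auction's expected revenue conditional on $E$, and put
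$$\mathrm{DEL}=\mathrm{OPT}-\frac{\ell}{W_0}\,(\mathrm{OPT}-\mathrm{ALL}).$$
Otherwise put $\mathrm{DEL}=\mathrm{OPT}$. In both cases $\mathrm{DEL}\ge\mathrm{ALL}$.

**Lemma 4.** *Without a gap, let $R=\mathrm{OPT}$. With a gap, let $R=(1-\beta)\mathrm{OPT}+\beta\,\mathrm{ALL}$, where either $\beta=1$, or $\mathrm{ALL}<\mathrm{OPT}$ and $\ell/W_0<\beta<1$. For every $\epsilon>0$ and all $\delta$ close enough to $1$, some admissible plan from the initial state has revenue within $\epsilon$ of $R$.*

The proof is in Appendix C.

### 5.1 Main Results

**Theorem 2.** *Without a gap, for any number of buyers and any matroid, the set of attainable revenues is $[0,\mathrm{OPT}]$.*

**Theorem 3.** *With a gap, one item, and $n\ge2$:*

*(a) Every revenue in $[\ell,\mathrm{DEL}]$ is attainable.*

*(b) Every PBE earns at least $\ell$. If $\mathrm{ALL}<\mathrm{OPT}$, there is $\gamma>0$ such that every PBE with $\delta\ge1/2$ earns at most $\mathrm{OPT}-\gamma$.*

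*Proof of Theorem 2 and Theorem 3(a).* By Lemma 4 and Theorem 1, $\mathrm{OPT}$ is attainable without a gap. With a gap, $\mathrm{DEL}$ is attainable. If $\mathrm{DEL}=\mathrm{ALL}$, take $\beta=1$, and otherwise let $\beta$ decrease to $\ell/W_0$.

Now prefix $t$ passes to an admissible plan with revenue $W$. The new plan earns $\delta^tW$, and it is admissible as long as $\delta^tW\ge\ell+2\kappa n\Delta$. Consecutive values of $\delta^tW$ differ by at most $\Delta\cdot\mathrm{OPT}$. Hence every revenue down to $\ell$ is attainable. Finally, every PBE revenue lies in $[0,\mathrm{OPT}]$. ∎

Part (b) is proved in Appendix D. Together, the two theorems say exactly when commitment can be dispensed with.

**Corollary 2.** *With one item and at least two buyers, Myerson's revenue is attainable if and only if $\ell=0$ or $\mathrm{ALL}=\mathrm{OPT}$. In both cases the attainable set is $[\ell,\mathrm{OPT}]$.*

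### 5.2 Discussion

For identical buyers with strictly increasing virtual values, $\mathrm{ALL}$ is the revenue of a second-price auction with no reserve. Moreover, $W_0$ is a conditional expectation of the second-highest value, so $W_0>\ell$. Whenever the optimal reserve binds, negotiation can therefore beat this auction, and it does so by delaying trade for a length of real time that does not vanish.

For two buyers uniform on $[1/4,5/4]$, we have $\mathrm{ALL}=7/12$, $\mathrm{OPT}=7/12+9/256$, and $W_0=3/8$. The seller can keep a third of the gain from a reserve price. For values uniform on $[\ell,\ell+1]$, the ratio $\ell/W_0$ vanishes as $\ell\to0$. The sharp discontinuity between the gap and no-gap cases is thus special to a single buyer.

Three questions remain. When $\ell>0$ and $\mathrm{ALL}<\mathrm{OPT}$, we do not know whether $\mathrm{DEL}$ is the highest attainable revenue. Our construction uses the common lowest value, and we make no claim when lowest values differ. Finally, our equilibria are not stationary, and we leave open what stationarity would select.

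## Appendix A: Proof of Lemma 2

Our bound on $\Delta$ gives $\delta^n\ge1/2$ and $2\kappa n\Delta\le c$.

In a reference plan, every offer with a positive cutoff is accepted with probability $1/2$. After buyer $j$ rejects such an offer, $x_j\le1/2$. Without a gap, this is because a pause of depth $1/2$ precedes his next turn. With a gap, it is because the next offer goes to another buyer, who accepts with probability at least $1/2$. By (2), the price at cutoff $y$ is therefore at least
$$\ell+d_j(y)/2\ \ge\ \ell+y/(2\kappa).\tag{3}$$

Consider a node with $s>\sigma$, and let $j$ have cutoff $s$. At most $n-1$ other offers precede his next turn. So with probability at least $2^{-n}$, they are all rejected and he accepts, at a price of at least $\ell+s/(4\kappa)$.

Without a gap, the discount factor up to his turn is at least $\delta^n/2\ge1/4$. The revenue is then at least $2^{-n}s/(16\kappa)=cs$.

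With a gap, this discount factor is at least $1/2$. Every price is at least $\ell$. The number $\tau$ of rejections before the sale has mean at most $1$, so $\mathbb E[\delta^\tau]\ge1-\Delta$. Since $\ell\le2\kappa s$, the revenue is at least
$$\ell-\Delta\ell+2cs\ \ge\ \ell+(2c-2\kappa\Delta)s\ \ge\ \ell+cs .$$

In both regimes, $\ell+cs\ge\ell+2\kappa n\Delta s\ge B$. A node with $s\le\sigma$ occurs only with a gap, and there the revenue and the floor both equal $\ell$. ∎

## Appendix B: Proof of Lemma 3 and Corollary 1

We use induction on the number of active buyers, so we may fix a tight plan from $\omega+i$. (If that state is terminal, the plan is trivial.) Put $A=\delta B(\omega+i)$. Put $b(y)=B(\omega[y])$, extended to $y\in[0,1]$ by the same formula. Let $m$ be the largest cutoff of an active buyer other than $i$, with $m=0$ if there is none.

With a gap $A=0$, and without one $A\le b(0)$. So in both regimes,
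$$\ell+A\le b(y)\quad\text{for all }y.\tag{4}$$

**Step 1: A family of plans.** For $z\in(0,\bar\theta]$, let $\Gamma(z)$ be the revenue of $G_i(\omega[z])$. Let $\pi(z)\ge\ell$ be the price (2) of an offer to $i$ with cutoff $z$ whose rejection leads to that plan.

The shape of $G_i(\omega[z])$ and its acceptance probabilities do not depend on $z$. With a gap, this uses $z\le\sigma$, so that only the other buyers' cutoffs determine when the halving stops. Hence the other buyers' prices do not depend on $z$. At each node, $x_i$ is a step function whose jumps lie in $\{z2^{-k}:k\ge0\}\cup\{0\}$ and have sizes independent of $z$. Since $v_i$ is uniformly continuous, $\Gamma$ and $\pi$ extend continuously to $[0,\bar\theta]$, with $\pi(0)=\ell$.

For $y\in(0,q_i]$ and $\theta\in[0,\bar\theta]$, let $D(y,\theta)$ be the following plan from $\omega[y]$. Buyer $i$ is offered the cutoff $\theta y$. Acceptance leads to the tight plan from $\omega+i$. If $\theta>0$, rejection leads to $G_i(\omega[\theta y])$. The revenue of $D(y,\theta)$ minus the floor is
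$$g(y,\theta)=(1-\theta)\big(\pi(\theta y)+A-b(y)\big)+\theta\big(\delta\Gamma(\theta y)-b(y)\big).$$
Both subplans are admissible, so $D(y,\theta)$ is tight when $g(y,\theta)=0$. Type $y$ accepts at the root, so the quantity $P$ of the lemma is
$$P(y,\theta)=\Delta v_i(y)+\delta\pi(\theta y).$$
These formulas define continuous functions on $[0,1]\times[0,\bar\theta]$. By (4), $g(y,0)\le0$. At a zero of $g$,
$$\pi(\theta y)+A-b(y)=\frac{\theta}{1-\theta}\big(b(y)-\delta\Gamma(\theta y)\big).\tag{5}$$

**Step 2: Zeros of $g$.** We find a continuous function $\hat g$ with $\hat g(y,0)\le0\le\hat g(y,\bar\theta)$, such that every zero of $\hat g$ is a zero of $g$ and satisfies
$$\pi(\theta y)+A\le b(y)+\kappa\Delta y.\tag{6}$$

*Case 1: $\ell=0$ or $m>\sigma$.* Take $\hat g=g$ and write $M=\max(m,y)$. Here $\ell\le2\kappa m$ and $b(y)\le\ell+2\kappa n\Delta M$. By Lemma 2 and continuity, $\Gamma(z)\ge\ell+c\max(m,z)$. Therefore
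$$b(y)-\delta\Gamma(\theta y)\le K\Delta M-\tfrac c2\max(m,\theta y).\tag{7}$$
We also have $\pi+A-b\ge-K\Delta M$ and $\max(m,\bar\theta y)\ge\bar\theta M$. So
$$g(y,\bar\theta)\ge(c\bar\theta^2/2-K\Delta)M\ge0 .$$

Now take a zero of $g$. If the right side of (5) is nonpositive, then (6) holds. Otherwise the right side of (7) is positive. Since $K\Delta\le c/2$, this forces $y>m$, and then $\theta<2K\Delta/c$. So the right side of (5) is at most
$$2\theta K\Delta y\le4K^2\Delta^2y/c\le\kappa\Delta y .$$

*Case 2: $\ell>0$ and $m\le\sigma$.* Now $G_i(\omega[z])$ sells at once to another buyer at price $\ell$. Hence $\Gamma=\ell$, $\pi=v_i$, and $A=0$. Take $\hat g(y,\theta)=g(\max(y,\sigma),\theta)$.

For $y\ge\sigma$ we have $b(y)=\delta\ell+2\kappa\Delta y$, and so
$$g(y,\theta)=(1-\theta)\big(d_i(\theta y)+\Delta\ell\big)-2\kappa\Delta y\ \ge\ \Big(\frac{\theta}{2\kappa}-2\kappa\Delta\Big)y .$$
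Since $4\kappa^2\Delta\le\bar\theta$, this gives $\hat g(y,\bar\theta)\ge0$ for all $y$. It also shows that a zero with $y\ge\sigma$ has $\theta\le4\kappa^2\Delta$. The right side of (5) is then at most
$$2\theta\cdot2\kappa\Delta y\le16\kappa^3\Delta^2y\le\kappa\Delta y .$$

For $y<\sigma$, use $\ell=2\kappa\sigma$ to write
$$\hat g(y,\theta)=(1-\theta)\,d_i(\theta\sigma)-\theta\Delta\ell\ \ge\ \theta\sigma\Big(\frac1{2\kappa}-2\kappa\Delta\Big).$$
A zero must therefore have $\theta=0$. There $\pi(0)=b(y)=\ell$, so $g(y,0)=0$ and (6) holds.

**Step 3: A fixed point.** Map each $(y,\theta)$ in the rectangle $[0,q_i]\times[0,\bar\theta]$ to the point of the rectangle nearest to
$$\big(y+p-P(y,\theta),\ \theta-\hat g(y,\theta)\big).$$
By Brouwer's theorem, this map has a fixed point $(y,\theta)$.

At the fixed point, $\hat g>0$ would force $\theta=0$, and $\hat g<0$ would force $\theta=\bar\theta$. Step 2 excludes both, so $\hat g=0$. Likewise, $P>p$ would force $y=0$, and $P<p$ forces $y=q_i$. Since $P(0,\theta)=\ell<p$, we conclude that $y>0$ and that property 1 holds.

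By Step 2, $D(y,\theta)$ is tight. By (6) and $\pi\ge\ell$,
$$P+A=\pi(\theta y)+A+\Delta\big(v_i(y)-\pi(\theta y)\big)\le b(y)+2\kappa\Delta y .$$
This is property 2. Finally, if $p>H$ then $P\le H<p$, so $y=q_i$ and the plan is a tight plan from $\omega$. ∎

*Proof of Corollary 1.* Apply Theorem 1 to the tight plan $D(1,\theta)$ constructed for buyer $i$ at the initial state. Here $m=1$, so Case 1 applies. By (7), $\delta\Gamma-b\ge c/2-K\Delta\ge c/4$. The equation $g=0$ then gives $\theta c/4\le b-\ell\le K\Delta$. So buyer $i$ rejects with probability $\theta\le4K\Delta/c$. ∎

## Appendix C: Proof of Lemma 4

**The plan.** Fix a small $\eta>0$ and let $y_i(\lambda)=\Pr[\varphi_i(r_i)<\lambda]$. For almost every $r$, we have $r\ge y_i(\lambda)$ if and only if $\varphi_i(r)\ge\lambda$.

The seller goes through the multiples $\lambda$ of $\eta$ in decreasing order, starting above $H$. At each level she goes through the buyers in index order and offers buyer $i$ the cutoff $\max(\eta,y_i(\lambda))$. She skips the offer, using no time, if he is inactive or if it would not lower his cutoff. Call these the *scheduled* offers. Their number is bounded independently of $\delta$.

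- *No gap.* The last level is $0$. A pause of depth $\eta$ follows, and then the reference plan.
- *Gap.* The last level is the first one at or below $\ell-\kappa$, after which every cutoff equals $\eta$. A pause of depth $\beta$ is inserted after level $0$. At the end comes $G_i$, where $i$ received the last scheduled offer.

**Revenue.** Let $\eta\to0$, with $\delta\to1$ fast enough that the discounting over the scheduled offers vanishes. For almost every type profile, all types eventually exceed $\eta$. Rounding down to multiples of $\eta$ preserves whether each $\varphi_i(r_i)$ is nonnegative, and eventually preserves every strict comparison between them. Ties are broken by index throughout.

Without a gap, the discounted allocation therefore converges almost everywhere to that of the greedy algorithm on the nonnegative ironed virtual values. In a matroid, this algorithm selects a feasible set of maximum weight. With a gap, it converges to the rule that serves the highest ironed virtual value, with weight $1$ if that value is nonnegative and weight $\beta$ otherwise.

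The interim allocations then converge almost everywhere. They are monotone, so they converge outside a countable set, which is null for $dv_i$. By bounded convergence, each $\mathrm{Rev}_i(x_i)$ converges. The limiting rule depends on types only through the $\varphi_i$, so by Myerson's second fact the limiting revenue is $R$.

Suppose there is a gap and $\beta<1$. For small $\eta$, the state at the pause is $(y_i(0))_i$, which represents conditioning on $E$. The same convergence argument shows that the revenue at the node following the pause tends to $W_0$.

We may thus fix $\eta$ so that, for all $\delta$ near $1$, the plan's revenue is within $\epsilon$ of $R$. When there is a gap and $\beta<1$, we also require that $\beta$ times the revenue after the pause exceed $\ell$ by a fixed margin. This is possible because $\beta W_0>\ell$.

**Admissibility.** The nodes of the reference plan meet the floor by Lemma 2. Call any other nonterminal node *safe* if its revenue exceeds $\ell$ by a positive margin that is uniform for $\delta$ near $1$. Since $B\le\ell+2\kappa n\Delta$, it suffices to show that all these nodes are safe.

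Every scheduled offer has price at least $\ell$ and is rejected with some probability $\rho\ge\eta$. Its revenue is at least $(1-\rho)\ell+\rho\delta W^{\rm rej}$, where $W^{\rm rej}$ is the revenue at its rejection child. So it is safe if that child is safe. We work backward from the end of the schedule.

Without a gap, the reference plan begins with $s\ge\eta$. So each node of the preceding pause has revenue at least $\delta\eta\cdot c\eta$ and is safe. Hence every scheduled offer is safe.

With a gap, consider the last scheduled offer. If it is rejected, the next offer goes to a different buyer, who accepts with probability at least $1/2$. As in (3), its price is at least $\ell+\eta/(2\kappa)$. It is accepted with a positive probability that does not depend on $\delta$, and its rejection child has revenue at least $\ell$. So it is safe. If $\beta=1$ there is no pause. If $\beta<1$, each node of the pause has at least $\delta\beta$ times the revenue that follows the pause, and is safe by the choice of $\eta$. Hence every scheduled offer is safe. ∎

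## Appendix D: Proof of Theorem 3(b)

**Lower bound.** This is the argument of Fudenberg, Levine and Tirole (1985). Fix a PBE and a buyer $i$. Let $U\in[0,\ell]$ be the supremum of the continuation payoff of his type $0$ over all histories.

Type $0$ can imitate type $r$, so type $r$ never expects more than $U+d_i(r)$. Every type therefore strictly prefers to accept any price below $\ell-\delta U$. Acceptance ends the game, so the seller never offers him such a price, since a slightly higher one would be better. It follows that $U\le\delta U$, and so $U=0$. Every price below $\ell$ is then accepted, and the seller's continuation revenue is at least $\ell$ after every history with no sale.

**Upper bound.** Let $\tau$ be the period of sale, with $\tau=\infty$ if there is none. No buyer accepts a price above $H$. So the lower bound gives
$$\mathbb E[\delta^{\tau-t}\mid\tau\ge t]\ge\ell/H$$
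whenever $\Pr[\tau\ge t]>0$. Put $\alpha=\ell/(2H)$, and let $T$ be the length of a pause of depth $\alpha$. Then $\Pr[\tau<t+T\mid\tau\ge t]\ge\alpha$, and hence $\Pr[\tau\ge kT]\le(1-\alpha)^k$ for all $k$. Since $\delta\ge1/2$, we also have $\delta^T\ge\alpha/2$.

If $\mathrm{ALL}<\mathrm{OPT}$, there is $a>0$ such that the event $\{\max_i\varphi_i(r_i)\le-a\}$ has probability $\mu>0$. Choose $k$ with $(1-\alpha)^k\le\mu/2$. With probability at least $\mu/2$, this event occurs and the item is sold before period $kT$. By Myerson's two facts, revenue is at most the expected discounted ironed virtual value of the buyer served. This is at most
$$\mathrm{OPT}-a\,\frac\mu2\Big(\frac\alpha2\Big)^k ,$$
and the subtracted term depends neither on $\delta$ nor on the equilibrium. ∎
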